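\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\arc}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\TP}{TP}
\DeclareMathOperator{\MSC}{MSC}
\DeclareMathOperator{\ConeCC}{ConeCC}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Periodic tropical rays and the curve attractor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ramadas related the fixed rays of the tropical moduli space correspondence to stable multicurves, and proposed a study of the global tropical dynamics. We extend her description to all periods. We then show that the tropical pullback map can have infinitely many periodic rays even when there is no Thurston obstruction: for every $n\ge6$ there is a rational function with exactly $n$ post-critical points and infinitely many periodic isotopy classes of curves. This disproves Pilgrim's finite global attractor conjecture.
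\end{abstract}
\maketitle

\section{Introduction}

A post-critically finite (PCF) branched covering $\varphi:S^2\to S^2$, with post-critical set $\bP$, acts on the simple closed curves of $S^2\setminus\bP$ by taking preimages. By Thurston's theorem \cite{DH}, if $\varphi$ has hyperbolic orbifold then the stable multicurves of this action decide whether $\varphi$ is equivalent to a rational function. Ramadas \cite{Ram} assembled the Thurston linear transformations into a piecewise linear self-map $\TP^{\trop}_\varphi$ of the space $\ConeCC(S^2,\bP)$ of weighted multicurves. Her main theorem says that this map descends to the tropicalization $\MSC^{\trop}_\varphi$ of Koch's moduli space correspondence \cite{Koch}, that the branches of $\MSC^{\trop}_\varphi$ are given by Thurston matrices, and that its fixed rays come from stable multicurves of maps Hurwitz equivalent to $\varphi$. She proposed going on to study the global dynamics.

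For rational functions there is a precise prediction about the global dynamics. Let $f$ be a PCF rational function with hyperbolic orbifold. Pilgrim's \emph{finite global attractor conjecture} \cite[Conjecture 1.1]{PilSurvey} asserts that there is a finite set of isotopy classes that contains, for every curve $\gamma$ and all large $k$, every nontrivial component of $f^{-k}(\gamma)$. In tropical terms, every orbit of $\TP^{\trop}_f$ should end up in one finite subcomplex.

Pilgrim proved that each iterate of $f$ has only finitely many completely invariant multicurves \cite[Theorem 1.5]{Pil}. The conjecture holds for polynomials (Belk, Lanier, Margalit and Winarski \cite{BLMW}; see also \cite{WZ}), for critically fixed maps (Hlushchanka \cite{Hlu}), for certain gluings of polynomials (Wu \cite{Wu}), and whenever $|\bP|=4$ (Bartholdi, Dudko and Pilgrim \cite{BDP}). Kahn and Park \cite{KP} recently obtained restrictions on a possible counterexample. Infinite families of periodic curves were known for Latt\`es maps and for obstructed maps \cite{KPS,PilSurvey}.

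In this article we pass from fixed rays to periodic rays, and find that the prediction fails.

\begin{theorem}\label{thm:main}\hfill
\begin{enumerate}
\item (Proposition \ref{prop:cycles}.) For every $\varphi$ and $N\ge1$, the cycles of rays of $\MSC^{\trop}_\varphi$ of length $N$ and scaling factor $\lambda>0$ come from multicurves that are stable, with Thurston eigenvalue $\lambda$, for a composition of $N$ maps Hurwitz equivalent to $\varphi$.
\item (Sections \ref{sec:arcs}--\ref{sec:periodic}.) For every $n\ge6$ there is a PCF rational function $f$ with $|\bP|=n$ such that, for infinitely many $N$, the map $\TP^{\trop}_f$ has a ray of exact period $N$. Each of these rays is spanned by a single curve, and they all lie over the same ray of $\M^{\trop}_{0,\bP}$.
\end{enumerate}
\end{theorem}

Part (1) is a short deduction from \cite{Ram}, where the case $N=1$ is treated. The substance of the article is part (2). A map with at least five post-critical points has hyperbolic orbifold, and an attractor must contain every periodic curve. Hence:

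\begin{cor}
The finite global attractor conjecture is false for $|\bP|=n$, for every $n\ge6$.
\end{cor}

The conjecture on $\mathsf X$-rays in \cite[\S1.3]{BDP} implies Pilgrim's conjecture, so it is false as well.

Our map is a composition of two affine maps of the pillowcase, one of which is blown up along two arcs. Besides the four corners we mark two points $p^\pm$. A straight curve that is twisted between $p^-$ and $p^+$ by a suitable large amount avoids the blow-up, and pulls back linearly until that twisting is used up. We choose its slope, by B\'ezout's identity, so that at this moment it is highly twisted about two vertical curves. The blow-up then converts these vertical twists into exactly the horizontal twists that we started with.

Blowing up arcs is due to Pilgrim and Tan \cite{PT}. Blown-up Latt\`es maps are used to study the action on curves in \cite{KPS,BHI}, and composition with a Latt\`es map of high degree is suggested, for a different purpose, in \cite{PilSurvey}. The analysis of twisting in \cite{BDP}, which singles out subsurfaces of Latt\`es type as a difficulty in higher dimension, guided the construction.

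\begin{rem}
We do not settle the case $|\bP|=5$, and we do not produce a wandering curve. Our maps have very large degree and no periodic critical points, so the conjecture remains open for hyperbolic rational functions.
\end{rem}

\subsection{Organization}
Section \ref{sec:tropical} recalls the tropical set-up and proves Theorem \ref{thm:main}(1). Section \ref{sec:arcs} introduces coordinates on a family of arcs. In Section \ref{sec:cover} we build the blown-up map and compute its action on these arcs. In Section \ref{sec:rational} we obtain rational functions, and in Section \ref{sec:periodic} we find their periodic curves.

\section{Periodic rays of the tropical correspondence}\label{sec:tropical}

A curve is \emph{trivial} if it is inessential or peripheral. For a branched cover $F$ of marked spheres, $\TP_F$ denotes the pullback map on Teichm\"uller spaces. The map $\TP^{\trop}_F$ is linear on each cone, and sends a curve $\gamma$ to $\sum\gamma'/\deg(F|_{\gamma'})$, summed over the nontrivial components $\gamma'$ of $F^{-1}(\gamma)$.

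We use the following from \cite[\S3.3, \S7.1]{Ram}. The map $\rho^{\trop}:\ConeCC(S^2,\bP)\to\M^{\trop}_{0,\bP}$ is the quotient by the pure mapping class group. The correspondence $\MSC^{\trop}_\varphi$ is a pair of maps $\pi_1^{\trop},\pi_2^{\trop}:\cH^{\trop}(\varphi)\to\M^{\trop}_{0,\bP}$. There is a surjection $\nu^{\trop}_\varphi:\ConeCC(S^2,\bP)\to\cH^{\trop}(\varphi)$ with
\begin{equation}\label{eq:descent}
\pi_1^{\trop}\circ\nu^{\trop}_\varphi=\rho^{\trop},\qquad \pi_2^{\trop}\circ\nu^{\trop}_\varphi=\rho^{\trop}\circ\TP^{\trop}_\varphi .
\end{equation}

A \emph{cycle of length $N$ and scaling factor $\lambda>0$} is a sequence $x_0,\dots,x_{N-1}$ of nonzero points of $\cH^{\trop}(\varphi)$ with $\pi_2^{\trop}x_i=\pi_1^{\trop}x_{i+1}$ for $i<N-1$ and $\pi_2^{\trop}x_{N-1}=\lambda\pi_1^{\trop}x_0$.

\begin{prop}\label{prop:cycles}
The sequence $(x_i)$ is such a cycle if and only if there are pure mapping classes $g_i$ and nonzero weighted multicurves $w_i$ with
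\[
\nu^{\trop}_\varphi(w_i)=x_i,\qquad \TP^{\trop}_{\varphi\circ g_i}(w_i)=w_{i+1}\quad(0\le i<N),\qquad w_N=\lambda w_0 .
\]
In that case the support of $w_0$ is stable for $(\varphi\circ g_0)\circ\dots\circ(\varphi\circ g_{N-1})$, with Thurston eigenvalue $\lambda$.
\end{prop}

\begin{proof}
Given a cycle, choose $w_i$ over $x_i$ and put $w_N=\lambda w_0$. By \eqref{eq:descent}, $\TP^{\trop}_\varphi(w_i)$ and $w_{i+1}$ have the same image under $\rho^{\trop}$. So $g_i^{-1}\TP^{\trop}_\varphi(w_i)=w_{i+1}$ for some $g_i$, as required. The converse follows from \eqref{eq:descent} and the invariance of $\rho^{\trop}$. Finally, $w_0$ is a strictly positive eigenvector of the Thurston matrix of its support, so $\lambda$ is the spectral radius of that matrix.
\end{proof}

\section{Arcs on the pillowcase}\label{sec:arcs}

All covers preserve orientation and are considered up to isotopy relative to the marked points. Let $T_\gamma$ be the right-handed Dehn twist about $\gamma$. Suppose that the components $\gamma_i$ of $F^{-1}(\gamma)$ have degrees $d_i$, all dividing $k$. Then (see \cite[\S3]{Pil})
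\begin{equation}\label{eq:lift}
T_\gamma^k\circ F=F\circ\prod\nolimits_i T_{\gamma_i}^{k/d_i}.
\end{equation}
Twists about trivial curves may be omitted from the product.

If $\xi$ is an arc joining two marked points, let $\partial\xi$ be the boundary of a thin neighbourhood of it. We write $\xi\xrightarrow{F}\xi'$ if some component of $F^{-1}(\partial\xi)$ is isotopic to $\partial\xi'$. We call this step \emph{clean} if all the other components are trivial.

\subsection{Coordinates}
Let $S$ be the quotient of $\R^2$ by the maps $v\mapsto\pm v+\Z^2$. We picture it as the cylinder $\R/\Z\times[0,\frac12]$ with both boundary circles folded. Until Section \ref{sec:more}, $\bP$ consists of the four corners
\[
L^-=(0,0),\quad R^-=(\tfrac12,0),\quad L^+=(0,\tfrac12),\quad R^+=(\tfrac12,\tfrac12)
\]
and the two points $p^\pm=(-\frac14,\frac14\pm\eta)$, where $\eta>0$ is small. Let $\beta^-,\delta,\beta^+$ be the horizontal circles at heights $\frac18,\frac14,\frac38$, and put $U=T_{\beta^-}T_{\beta^+}$.

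For $z,m\in\R$, let $S(z,m)$ be $S$ with the two points moved to
\[
p^-=(-\tfrac14+z+\tfrac m2,\ \tfrac14-\eta),\qquad p^+=(-\tfrac14+z-\tfrac m2,\ \tfrac14+\eta).
\]
Varying the parameters $(z,m,\eta)$ identifies all these marked spheres with $(S,\bP)$, canonically up to isotopy.

Let $s$ be rational and $m$ an integer. Consider the straight arc that leaves $L^-$ in direction $(s,1)$ and stops at the first corner it meets. If it misses the point $(-\frac14+z+\frac m2,\frac14)$, then for all small $\eta$ it defines the same isotopy class in $S(z,m)$. We denote the corresponding class in $(S,\bP)$ by $\arc{s,z,m}$.

Let $A=\arc{1,0,0}$, which joins $L^-$ to $R^+$. Let $A_L$ and $A_R$ be the vertical segments $[L^-,L^+]$ and $[R^-,R^+]$, and put $\alpha_L=\partial A_L$, $\alpha_R=\partial A_R$.

\begin{lem}\label{lem:twists}
For integers $k^-,k^0,k^+$ with sum $k$,
\begin{equation}\label{eq:horizontal}
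T_{\beta^-}^{k^-}T_\delta^{k^0}T_{\beta^+}^{k^+}\arc{s,z,m}=\arc{s+2k,\ z+\tfrac12(k^+-k^-),\ m+k^0}.
\end{equation}
For integers $a,a'\ge0$ and $M=1+2(a+a')$,
\begin{equation}\label{eq:vertical}
T_{\alpha_L}^{-a}T_{\alpha_R}^{-a'}A=\arc{\tfrac1M,\ \tfrac{a'-a}{2M},\ 0}.
\end{equation}
\end{lem}

\begin{proof}
The first multitwist is a shear $(x,y)\mapsto(x+\chi(y),y)$, where $\chi$ takes the values $0,\ k^-,\ k^-+k^0,\ k$ at the heights $0,\ \frac14-\eta,\ \frac14+\eta,\ \frac12$. Deform $\chi$ to the function $2ky$. This straightens the image of the arc, to direction $(s+2k,1)$. Up to $O(\eta)$, it moves $p^-$ by $\frac k2-k^-$ and $p^+$ by $\frac k2-k^--k^0$. This gives \eqref{eq:horizontal}.

For \eqref{eq:vertical}, work in the strip $0\le x\le\frac12$ of $\R^2$. For $S(z,0)$ with $|z|<\frac14$, the points $p^\pm$ appear in pairs near $(\frac14-z,-\frac14+\Z)$. The left-handed twists are upward shears on the two sides of these points. They take $A$ to a graph from $(0,0)$ to $(\frac12,\frac M2)$ that passes between the pairs at heights $a-\frac14$ and $a+\frac34$. For $z=\frac{a'-a}{2M}$, the straight segment with the same endpoints passes at height $M(\frac14-z)=a+\frac14$, through the same gap.
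\end{proof}

\subsection{Affine maps}
Let $D,c$ be positive integers congruent to $1$ modulo $4$, and let $d$ be even. The map $(x,y)\mapsto(Dx,cy)$ takes $S(z/D,(m+d)/D)$ to $S(z,m)$, preserving the labelled marked points (with $\eta/c$ in place of $\eta$ in the domain). It therefore defines a cover $\Lambda_{D,c,d}$ of $(S,\bP)$ that fixes $\bP$ pointwise.

\begin{lem}\label{lem:affine}
If $D\mid m+d$, then
\[
\arc{s,z,m}\xrightarrow{\Lambda_{D,c,d}}\arc{cs/D,\ z/D,\ (m+d)/D}.
\]
If the denominator of $cs/D$ is $D$ times that of $s$, then the preimage of $\partial\arc{s,z,m}$ is connected.
\end{lem}

\begin{proof}
The component through $L^-$ of the preimage of the straight arc is the straight arc of direction $(cs/D,1)$. If $s=u/v$ in lowest terms, the last hypothesis says that $(cu,Dv)$ is primitive. Its image is $cD\,(u,v)$, so the lifted curve has the full degree $cD$.
\end{proof}

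\section{A blown-up affine map}\label{sec:cover}

Fix the constants
\[
q=721,\qquad E=q^3,\qquad r=\tfrac13(E-1),\qquad m_*=\tfrac13(E/q-1),\qquad h=\tfrac12(q-1),\qquad Q=250q .
\]
Since $q\equiv1\pmod{720}$, one third of the difference of any two powers of $q$ is a multiple of $240$. In particular $r$ and $m_*$ are even. Note also that $r=qm_*+\frac13(q-1)$. In this section we construct a cover $G_j$ for each integer $0\le j\le121q$.

\subsection{Rows, bands and stars}
Let $H$ be the open rectangle $(-\frac38,-\frac18)\times(\frac18,\frac38)$, which contains $p^\pm$, and let $Y=S\setminus H$. Then $Y$ is the union of the discs $B^-=\{y\le\frac18\}$ and $B^+=\{y\ge\frac38\}$ and a band that crosses $\delta$ once. The arcs $A_L$, $A$ and $A_R$ run through the band. The arc $A$ is parallel to $A_L$ in $B^-$ and to $A_R$ in $B^+$.

Put $\Lambda_0=\Lambda_{q,5,0}$. The preimage $\Lambda_0^{-1}(\delta)$ consists of five horizontal circles, which we call \emph{rows} $1,\dots,5$ from the bottom up. Row $3$ is $\delta$. Each row is crossed by $q$ lifts of the band, also called \emph{bands}. The preimage of $B^-\cup B^+$ has six components $Y_0,\dots,Y_5$, with row $i$ between $Y_{i-1}$ and $Y_i$. The component $Y_i$ lies over $B^-$ for even $i$ and over $B^+$ for odd $i$. Each band of row $4$ contains, from left to right, a lift of $A_R$ and a lift of $A_L$.

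We enlarge row $4$ as follows. Take a circle with $E-q$ new bands, and mark two points $R_i,L_i$, in this order, on the $i$th band. On each side of the circle choose a noncrossing partition of these points, in which each class consists only of $R$'s or only of $L$'s. Draw each class as a \emph{star} in the disc on that side.

The boundary of a region between stars passes periodically along a band, an $L$-star, a gap between bands, and an $R$-star. So the region maps onto a hemisphere slit along $A_L\cup A_R$, with branching only over $p^+$ or $p^-$. Map the lower disc to $\{y\ge\frac14\}$ and the upper disc to $\{y\le\frac14\}$, as in row $4$. We get a cover $\Phi$ of $S$, of degree $E-q$, for which the stars form the preimage of $A_L\cup A_R$.

Now slit the domain of $\Lambda_0$ along a lift of the segment $[p^-,p^+]$ that crosses row $4$. Slit the domain of $\Phi$ along a lift of the same segment, and glue crosswise. The resulting cover agrees with $\Lambda_0$ outside one component of $\Lambda_0^{-1}(H)$. We identify its domain with $S$ accordingly, keeping row $4$ in place. This row now has degree $E$ and carries $E$ bands, of which the $q$ old ones are consecutive. The ends of the slit are critical points over $p^-$ and $p^+$.

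The cover $G_j$ will be obtained by enlarging rows $4$ and $2$ in this way.

\subsection{The choice of stars}
It is easier to prescribe the stars for the twisted cover $G_j'=T_\delta^{-r}\circ G_j$. Represent $T_\delta^r$ by a shear that increases from $-r/2$ to $r/2$ in the annulus $|y-\frac14|<\eta/2$ and is odd about $y=\frac14$. Then $G_j'^{-1}(Y)$ is obtained from $G_j^{-1}(Y)$ by cutting all bands along the rows, and joining each lower half to the upper half $r$ places to its right.

Between rows $2$ and $4$, the lifts of $A_L$ and $A_R$ under $G_j'$ form $2q$ paths $\ell_i$, $i\in\Z/2q$, numbered from left to right. Each has three edges, one through each of rows $2,3,4$. We let $\ell_0$ (over $A_L$) and $\ell_1$ (over $A_R$) pass through the band containing $(\frac14,\frac14)$. Thus the bands of row $3$ contain the pairs $\ell_{2i},\ell_{2i+1}$.

Place the slit in row $4$ between $\ell_2$ and $\ell_3$. Number the bands of $G_j'$ in row $4$ by $\Z/E$, from left to right, so that band $i$ contains $\ell_{2i+1}$ and $\ell_{2i+2}$ for $1\le i\le q$. The lower halves of bands $1,\dots,q$ are old, and are attached to $Y_3$. The upper halves of bands $E-r+1,\dots,E-r+q$ are old, and are attached to $Y_4$. Exactly one of the latter bands, say band $t$, contains a lift of $A$ that continues upwards through $Y_4$ and row $5$ directly to the marked point $R^+$.

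Let $I\subset\{1,\dots,Q\}$. For $i\in I$ put
\[
V_i=\{-i,\ q+2i-1,\ q+2i,\ q+2i+1\},\qquad W_i=\{-i,\ q+2i\}.
\]
For the other $i\in\{1,\dots,Q\}$ put $V_i=\{q+2i-1,\ q+2i+1\}$. We place stars on the following sets of bands. All remaining points on new half-bands are singleton classes.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l}
 & $L$-stars & $R$-stars\\ \hline
upper side & $\{h,q-1\}$,\quad $\{q,q+1\}$,\quad $V_i$ ($i$ even) & $\{h,q\}$,\quad $W_i$ ($i\in I$ odd)\\
lower side & $W_i$ ($i\in I$ even) & $V_i$ ($i$ odd),\quad $\{q+2Q+1,\ t\}$
\end{tabular}
\end{center}

These stars use only new half-bands, because $q+2Q+1<r$. They do not cross, for the following reasons. The three stars involving bands $h,q-1,q$ have their legs in the order $R_h,L_h,L_{q-1},R_q,L_q,L_{q+1}$. On each side, the star of index $i$ lies to the right of these three and of all stars of smaller index, except possibly for one leg at $-i$, which lies to the left of them all. The star containing $t$ lies to the right of all the others on its side.

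The half-turn $J(x,y)=(-\frac12-x,\frac12-y)$ commutes with $\Lambda_0$ and with our representative of $T_\delta^r$. It preserves $Y$ and $A$. It exchanges $A_L$ with $A_R$, $\beta^-$ with $\beta^+$, $p^-$ with $p^+$, row $2$ with row $4$, and $\ell_i$ with $\ell_{1-i}$.

We now define $G_j$. Enlarge row $4$ using a set $I$ with $j+2$ even and $j$ odd elements. Enlarge row $2$ by the $J$-conjugate of the same construction, using a set $I'$ with $j+1$ even and $j+1$ odd elements. The cover $G_j$ fixes $\bP$ pointwise, and its critical values are exactly the six points of $\bP$.

\begin{lem}\label{lem:preimages}\hfill
\begin{enumerate}
\item If $60q\mid k$, then $U^k$ lifts to $U^{5k/q}$ under both $G_j$ and $G_j'$.
\item All components of the preimages of $\alpha_L$ and $\alpha_R$ under $G_j'$ have degree dividing $60$, and
\[
\TP^{\trop}_{G_j'}(\alpha_L)=(j+1)\beta^-+\tfrac23\delta+(j+2)\beta^+,\qquad
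\TP^{\trop}_{G_j'}(\alpha_R)=(j+1)\beta^-+\tfrac23\delta+j\beta^+ .
\]
\item There is an integer $k_*$, independent of $j$, such that $A\xrightarrow{G_j'}U^{k_*}T_\delta^{m_*}A$. This step is clean.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The two covers give the same preimage of $\beta^-\cup\beta^+$. It contains the ten boundary circles of the $Y_i$. These have degree $q$; five are isotopic to $\beta^-$ and five to $\beta^+$. The other components bound new lifts of $B^\pm$, and are trivial. By the table, each new lift of $B^\pm$ meets at most four bands, so it has degree at most $4$. Apply \eqref{eq:lift}.

(2) The curves in question are the boundary curves of the components of the graph $G_j'^{-1}(A_L\cup A_R)$. A boundary curve that runs along $2e$ sides of edges has degree $e$. The graph has three kinds of component.

\emph{Two hexagons.} The stars on $\{h,q-1\}$ and $\{h,q\}$, together with their $J$-images, close up $\ell_0\cup\ell_{q+1}$ and $\ell_1\cup\ell_q$ into cycles of six edges. These lie over $A_L$ and $A_R$ respectively. Each has two boundary curves of degree $3$. We claim that both hexagons are isotopic to $\delta$.

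The band of row $3$ containing $\ell_{2i},\ell_{2i+1}$ passes the height of $p^+$ at $x=\frac14+(i+\frac r2)/q$. Since $p^+$ has $x\equiv\frac34$, it sits at the half-integer index
\[
i\equiv\tfrac q2-\tfrac r2\equiv\tfrac{q-1}3+\tfrac12\pmod q .
\]
So $p^+$ lies in one of the strips between $\ell_1$ and $\ell_q$. The strip between $\ell_2$ and $\ell_3$ is also one of these. It is joined, along the part of row $4$ between bands $q$ and $t$, to $Y_4$, and hence to $L^+$ and $R^+$, without crossing either hexagon. By symmetry, $p^-,L^-,R^-$ are joined to strips between $\ell_{q+1}$ and $\ell_{2q}$.

Thus each hexagon crosses $\delta$ exactly twice and partitions $\bP$ as $\delta$ does. Two opposite regions of the four cut out by the hexagon and $\delta$ are then unmarked, which proves the claim. Each hexagon contributes $\frac23\delta$.

\emph{One component for each element of $I$ and of $I'$.} For $i\in I$, the stars on $V_i$ and $W_i$ form a bigon through the bands $-i$ and $q+2i$, with one pendant edge on each side. Its two boundary curves have degree $2$. The bigon separates $Y_3$ from $Y_4$, so it contributes $\beta^+$. It lies over $A_L$ for even $i$ and over $A_R$ for odd $i$. Each element of $I'$ contributes $\beta^-$ in the same way, with $L$ and $R$ exchanged.

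\emph{Trees.} The remaining components are:
\begin{itemize}
\item the other $\ell_i$, where $\ell_2$ and $\ell_{-1}$ have one extra edge;
\item paths of two or four edges through $Y_4$ and $Y_5$, one of them extended by the star on $\{q+2Q+1,t\}$, and their $J$-images;
\item paths of one or two edges among the new bands.
\end{itemize}
Each has at most five edges and at most one marked point. So its boundary is trivial and has degree at most $5$. Adding the contributions proves (2).

(3) Each band contains one lift of $A$. These lifts are joined as the lifts of $A_L$ are over $B^-$, and as the lifts of $A_R$ are over $B^+$. Start at $(\frac14,\frac14)$ and go up. We follow $\ell_1$ to band $q$ of row $4$, pass through bands $q+1,q+3,\dots,q+2Q+1,t$, and arrive at $R^+$. Going down, we follow the $J$-image of this route to $L^-$. Call the whole path $\xi$. It does not depend on $I$ or $I'$.

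The component of $G_j'^{-1}(A)$ containing $\xi$ is $\xi$ with some pendant edges. The other lifts between rows $2$ and $4$ form $q-1$ paths. One pair of these is joined by the star on $\{h,q-1\}$, and a disjoint pair by its $J$-image. All remaining lifts form paths with free ends. So the other components are unmarked trees, and $A\to\xi$ is a clean step.

The path $\xi$ crosses $\delta$ once. It also crosses once each the upper boundary of $Y_2$ and the lower boundary of $Y_3$, which are isotopic to $\beta^-$ and $\beta^+$. These three curves cut $(S,\bP)$ into pairs of pants, and in each the relevant arc is unique up to twisting along the boundary. Hence $\xi=T_{\beta^-}^{k^-}T_\delta^{k^0}T_{\beta^+}^{k^+}A$ for unique integers $k^-,k^0,k^+$. Invariance under $J$ gives $k^-=k^+=:k_*$.

Finally, in the universal cover of the cylinder, $\xi$ passes the heights of $p^\pm$ at
\[
x=\tfrac14\pm\tfrac r{2q}=\tfrac14\pm\tfrac{m_*}2\pm\tfrac{q-1}{6q},
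\]
up to $O(\eta)$. The marked points lie at $x\in-\frac14+\Z$, and $m_*$ is even. So $k^0=m_*$.
\end{proof}

\subsection{Two ways of pulling back}
For $0\le b<60$ put $G_{j,b}=G_j\circ U^{-b}$. Pulling back by $G_{j,b}$ means pulling back by $G_j$ and then applying $U^b$.

\begin{prop}\label{prop:modes}\hfill
\begin{enumerate}
\item If $E\mid m$, then
\[
\arc{s,z,m}\xrightarrow{G_{j,b}}\arc{\frac{5s-4m+4qm/E}{q}+4b,\ \frac zq,\ \frac mq}.
\]
This step is clean if it multiplies the denominator of $s$ by $q$.
\item Let $a,a'\ge0$ be multiples of $60$, and let $k$ be a multiple of $60q$. Put
\[
M=1+2(a+a'),\quad z=\tfrac12(a'-a),\quad X=a+\tfrac12j(M-1),\quad s_*=2-M+4k_*+\tfrac23(E/q-M).
\]
Then there is a clean step
\[
\arc{4k+2r+\frac1M,\ \frac zM,\ r}\xrightarrow{G_{j,b}}\arc{s_*+4b+\frac{20k}q-4X,\ z,\ \frac{E/q-M}3}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{eq:horizontal}, $\arc{s,z,m}=T_\delta^m\arc{s-2m,z,0}$. The arc $\arc{s-2m,z,0}$ misses the segment $[p^-,p^+]$, so it can be drawn in $Y$. Its preimage under $G_j$ is then its preimage under $\Lambda_0$, together with components inside two unmarked discs. By Lemma \ref{lem:affine} it pulls back to $\arc{5(s-2m)/q,z/q,0}$.

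The five rows have degrees $q,E,q,E,q$. So $T_\delta^m$ lifts to $T_\delta^{m/q}U^{m/q+m/E}$. Now apply \eqref{eq:horizontal}. The twists change the first coordinate by an integer, so the assertion about cleanness follows from Lemma \ref{lem:affine}.

(2) By Lemma \ref{lem:twists}, the arc on the left is $T_\delta^rU^kT_{\alpha_L}^{-a}T_{\alpha_R}^{-a'}A$. So we must pull back $U^kT_{\alpha_L}^{-a}T_{\alpha_R}^{-a'}A$ by $G_j'$ and apply $U^b$. By Lemma \ref{lem:preimages} and \eqref{eq:lift}, this is a clean step, with result
\[
U^{\,b+5k/q+k_*}\ T_{\beta^-}^{-(j+1)(a+a')}\ T_\delta^{\,m_*-\frac23(a+a')}\ T_{\beta^+}^{-(j+2)a-ja'}\ A .
\]
Evaluate this by \eqref{eq:horizontal}, using $A=\arc{1,0,0}$ and $a+a'=\frac12(M-1)$.
\end{proof}

\section{Fixed points on Teichm\"uller space}\label{sec:rational}

Let $D\ge E$ be a power of $q$, let $c$ be a positive integer with $c\equiv1\pmod{240q}$, and put
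\[
d=\tfrac13(ED-E/q),\qquad \Lambda=\Lambda_{D,c,d},\qquad f_{j,b}=G_{j,b}\circ\Lambda .
\]
Each $f_{j,b}$ is a PCF branched covering with post-critical set exactly $\bP$.

\begin{prop}\label{prop:rational}
We can choose $D$ and $c$, with $5c<qD$, so that every $f_{j,b}$ with $0\le j\le121q$ and $0\le b<60$ is combinatorially equivalent to a rational function.
\end{prop}

Let $\mathcal T$ be the Teichm\"uller space of $(S,\bP)$. Identify the Teichm\"uller space of $S$ marked only at the corners with the upper half-plane $\HH$, where $\tau$ corresponds to the complex coordinate $x+\tau y$. Let $\mu:\mathcal T\to\HH$ be the forgetful map.

Since $E/3$ is not an integer, the points $p^\pm$ of $S(0,E/3)$ remain distinct when $\eta=0$. Giving this marked sphere the coordinate $x+\tau y$ defines a holomorphic map $\iota:\HH\to\mathcal T$.

\begin{lem}\label{lem:limit}
If $D\to\infty$ and $c/D\to\kappa>0$, then $\TP_\Lambda$ converges locally uniformly to $w\mapsto\iota(\kappa\,\mu(w))$.
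\end{lem}

\begin{proof}
A point $w$ with $\mu(w)=\tau$ is the pullback of the structure $x+\tau y$ by a homeomorphism $g$ of $S$ that is isotopic to the identity relative to the corners. The isotopy lifts to $\R^2$, where it moves points a bounded distance. Its lift under $\Lambda$ is its conjugate by $\operatorname{diag}(D,c)$, which moves points by $O(1/D)$.

The coordinate $x+\tau y$ pulls back to a multiple of $x+(c/D)\tau y$. The marked points upstairs are those of $S(0,d/D)$, with $\eta/c$ in place of $\eta$, and $d/D\to E/3$. This proves pointwise convergence. The convergence is locally uniform because pullback maps do not increase Teichm\"uller distance.
\end{proof}

\begin{lem}\label{lem:psi}
Let $G=G_{j,b}$ and $\psi=\mu\circ\TP_G\circ\iota:\HH\to\HH$. Then $\psi$ is not an automorphism of $\HH$. Moreover, there is $\omega\in\HH$ such that $\psi(\tau)=\frac5q\tau+\omega+o(1)$, uniformly as $\operatorname{Im}\tau\to\infty$.
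\end{lem}

\begin{proof}
The identity map from $\iota(i)$ to $\iota(2i)$ is a Teichm\"uller map for the flat quadratic differential $\theta$ on the pillowcase. Its lift under $G$ has the same dilatation, and has the Beltrami form associated with $G^*\theta$. If $\psi$ were an isometry, this lift would be extremal relative to the four corners. By Teichm\"uller's uniqueness theorem, $G^*\theta$ would then be an integrable quadratic differential with poles only at the four corners, and so would have no zeros. But $G^*\theta$ vanishes at the critical points over $p^\pm$.

On the marked sphere used to define $\iota$, the mapping class $U^k$ is represented by the shear $(x,y)\mapsto(x+4ky,y)$. By Lemma \ref{lem:preimages}(1), there is therefore $k>0$ with $\psi(\tau+4k)=\psi(\tau)+20k/q$. So $\psi$ descends, under the exponential maps with these two periods, to a holomorphic self-map $\Psi$ of the punctured unit disc with winding number one. It extends with a simple zero at $0$, and it is not a rotation. The Schwarz lemma gives $0<|\Psi'(0)|<1$, which is the stated expansion.
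\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rational}]
Let $0<\kappa<q/5$ and put $\epsilon=1-5\kappa/q$. Substituting $\tau=\kappa v/\epsilon$ turns the equation $\kappa\psi(\tau)=\tau$ into $v=\omega+o(1)$ as $\epsilon\to0$, uniformly on the disc $|v-\omega|\le\frac12\operatorname{Im}\omega$. By Rouch\'e's theorem there is a solution for all small $\epsilon$. Fix one $\kappa$ that works for all of the finitely many pairs $(j,b)$.

For a given pair, let $\tau_0$ be the fixed point of $\kappa\psi$. Since $\psi$ is not an automorphism, $|\kappa\psi'(\tau_0)|<1$. The map
\[
F(w)=\iota\bigl(\kappa\,\mu(\TP_G(w))\bigr)
\]
fixes $\iota(\tau_0)$. Its derivative there has eigenvalues $\kappa\psi'(\tau_0)$ and $0$, so the fixed point is nondegenerate.

Let $D\to\infty$, and choose $c\equiv1\pmod{240q}$ with $c/D\to\kappa$. By Lemma \ref{lem:limit}, the holomorphic maps $\TP_{f_{j,b}}=\TP_\Lambda\circ\TP_G$ converge locally uniformly to $F$. So for large $D$ they have a fixed point, and $5c<qD$. A PCF branched covering whose pullback map has a fixed point is equivalent to a rational function \cite{DH}.
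\end{proof}

\section{Periodic curves}\label{sec:periodic}

Fix $D$ and $c$ as in Proposition \ref{prop:rational}.

\subsection{Six post-critical points}

\begin{prop}\label{prop:periodic}
For every odd $N\ge3$ there are $0\le j\le121q$ and $0\le b<60$ such that $\TP^{\trop}_{f_{j,b}}$ has a ray of exact period $N$. The ray is spanned by the boundary of an arc from $L^-$ to $R^+$.
\end{prop}

\begin{proof}
Put $M=D^Nq^{N-1}$ and $C=c^N5^{N-1}$. These integers are coprime, and $M\equiv1\pmod{720}$.

\emph{Step 1: the linear part of the orbit.} Take any $j,b$ and any arc
\[
\xi_0=\arc{s_0,\ z_0,\ \tfrac13(E/q-M)},\qquad s_0\in\Z .
\]
Pull it back alternately by $\Lambda$ and $G_{j,b}$, using $\Lambda$ a total of $N$ times and $G_{j,b}$ a total of $N-1$ times. By Lemma \ref{lem:affine} and Proposition \ref{prop:modes}(1), the third coordinate after the $i$th use of $\Lambda$ is
\[
m_i=\tfrac13\bigl(E-(qD)^{N-i}\bigr).
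\]
Indeed, for $i<N$ the number $m_i$ is a multiple of $240E$, so Proposition \ref{prop:modes}(1) applies, and $(m_i/q+d)/D=m_{i+1}$. Since $m_N=r$, we arrive at
\begin{equation}\label{eq:end}
\arc{\frac{Cs_0+K}M,\ \frac{z_0}M,\ r},
\end{equation}
where $K$ is an integer that does not depend on $j$, $s_0$ or $z_0$.

To find $K$ modulo $240$, multiply each first coordinate by the product of the factors $D$ and $q$ used so far. Modulo $240$, the resulting integer is unchanged by $\Lambda$, and is changed by $\sigma\mapsto5\sigma+4b$ under $G_{j,b}$. Hence
\[
K\equiv b\,(5^{N-1}-1)\pmod{240}.
\]

\emph{Step 2: closing up.} Let $s_*$ be as in Proposition \ref{prop:modes}(2), for our value of $M$. Then $s_*\equiv1+4k_*\pmod{240}$. We look for $b$ and for integers $k=60qu$ and $X=60v$ such that
\begin{equation}\label{eq:close}
C\left(s_*+4b+\tfrac{20k}q-4X\right)+K=1+(4k+2r)M .
\end{equation}
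This equation is equivalent to
\[
240\bigl((5C-qM)u-Cv\bigr)=1+2rM-K-C(s_*+4b).
\]
Modulo $240$, the right side is $1-5^{N-1}(1+4k_*)-b(5^N-1)$. The number $1-5^{N-1}(1+4k_*)$ is a multiple of $4$, and $(5^N-1)/4$ is prime to $60$ because $N$ is odd. So some $0\le b<60$ makes the right side a multiple of $240$. Fix this $b$.

The integer $qM-5C=(qD)^N-(5c)^N$ is positive and prime to $C$. So there is a solution $(u,v)$ with $0\le v<qM$. Divide $X=60v$ with remainder:
\[
X=a+\tfrac12j(M-1),\qquad 0\le a<\tfrac12(M-1).
\]
Then $0\le j\le121q$. Both $a$ and $a'=\frac12(M-1)-a$ are nonnegative multiples of $60$.

Let $\xi_0$ be the arc on the right in Proposition \ref{prop:modes}(2), for these values of $j,b,a,a',k$. It has the form required in Step 1. By \eqref{eq:close}, the arc \eqref{eq:end} obtained from it is the arc on the left in Proposition \ref{prop:modes}(2). One more pullback by $G_{j,b}$ therefore returns $\xi_0$. The $N$ arcs produced by $\Lambda$ thus form a cycle under pullback by $f_{j,b}$.

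\emph{Step 3: the period.} The first coordinate starts as an integer and ends with denominator exactly $M$. Each step of Step 1 multiplies the denominator by at most $D$ or $q$, as the case may be. So it multiplies it by exactly that factor, and all these steps are clean. The closing step is clean too. Hence each curve of the cycle has exactly one nontrivial preimage under $f_{j,b}$, and spans a periodic ray of $\TP^{\trop}_{f_{j,b}}$.

The $N$ first coordinates have the distinct denominators $D(qD)^i$, $0\le i<N$. So the $N$ curves are distinct, even after forgetting $p^\pm$. All our covers fix the corners, so all the arcs join $L^-$ to $R^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) for $n=6$]
There are finitely many pairs $(j,b)$, so one pair occurs in Proposition \ref{prop:periodic} for infinitely many $N$. By Proposition \ref{prop:rational}, the corresponding map $f_{j,b}$ is equivalent to a rational function $f$, and the equivalence conjugates the tropical pullback maps. All the curves obtained separate $\{L^-,R^+\}$ from the other marked points. So they lie over one ray of $\M^{\trop}_{0,\bP}$.
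\end{proof}

\subsection{More post-critical points}\label{sec:more}

\begin{proof}[Proof of Theorem \ref{thm:main}(2) for $n>6$]
Choose a set $Z$ of $n-6$ points on the horizontal circle through $p^-$. We require that their $x$-coordinates lie in $(0,\frac14)$ and differ from that of $p^-$ by elements of $\Z[1/q]$. In $S(z,m)$, let $Z$ move along with $p^-$. For large $D$, the map $\Lambda$ sends $Z$ to $p^-$, so it is a cover $(S,\bP\cup Z)\to(S,\bP)$.

Band $0$ of row $4$ carries only singleton stars. So it lies in an unmarked component of $G_j'^{-1}(Y)$ that maps homeomorphically to $Y$. In $Y\cap\{y<\frac14-\frac\eta2\}$, join each point of $Z$ to $L^-$ by an arc, with these arcs disjoint except at $L^-$. Blow up their lifts in that component: for each arc, glue in crosswise a copy of $S$ slit along it. This gives a cover $\widehat G_j:(S,\bP)\to(S,\bP\cup Z)$ whose set of critical values is $\bP\cup Z$. The map
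\[
\widehat f_{j,b}=\widehat G_j\circ U^{-b}\circ\Lambda
\]
has post-critical set $\bP\cup Z$.

The proof of Proposition \ref{prop:rational} applies to these maps, with $Z$ included in the marking that defines $\iota$. The points of $Z$ stay distinct from $p^+$ at $\eta=0$, because $E/3\notin\Z[1/q]$. For sufficiently divisible $k$, the twist $U^k$ still lifts to $U^{5k/q}$, because the altered lifts of $\beta^-$ are trivial. Choose $D$ and $c$ accordingly.

The proof of Proposition \ref{prop:periodic} also applies. Each arc $\xi$ produced by $\Lambda$ misses $Z$, being a preimage of an arc that misses $p^-$. Its third coordinate $m$ is either $r$ or a multiple of $E$. The arc $T_\delta^{-m}\xi$ misses $[p^-,p^+]$, and $H\cap Z=\emptyset$. So $\xi$ can be drawn in $T_\delta^m(Y)$, by an isotopy relative to $\bP\cup Z$.

For both kinds of $m$, the new blow-ups take place in a component of $G_j^{-1}(T_\delta^mY)$ that is contained in an unmarked disc. Hence $\widehat G_j^{-1}(\partial\xi)$ and $G_j^{-1}(\partial\xi)$ have the same nontrivial components. The cycles of Proposition \ref{prop:periodic} therefore give cycles for $\widehat f_{j,b}$, and we conclude as for $n=6$.
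\end{proof}

\end{document}
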